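\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ra}{\rightarrow}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\gw}{gw}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}

\title{Tight Bounds on Preserving Cuts in Subadditive Hypergraphs}
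\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hypergraphs with symmetric or monotone submodular splitting functions have cut sparsifiers of near-linear size, because their cuts can be simulated by sums of norms. We show that neither submodularity nor convexity is needed. The triangle inequality alone gives sparsifiers, and it gives them with no logarithmic loss. Our results are as follows:
\begin{enumerate}
\item Any sum of length functions (equivalently, of invariant pseudometrics) on any finite group $\Gamma$ has a $(1\pm\eps)$ sparsifier with $O(\log|\Gamma|/\eps^2)$ terms.
\item Any hypergraph on $n$ vertices with monotone \emph{subadditive} splitting functions has a $(1\pm\eps)$ cut sparsifier with $O(n/\eps^2)$ hyperedges, and this is optimal in both $n$ and $\eps$. Khanna, Putterman, and Sudan obtained $\widetilde O(n/\eps^2)$ for the monotone submodular subclass. For the whole class, the best earlier bound that we know of is $O(n^2/\eps^2)$.
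\item If the splitting functions are cut-rank functions of matrices over fields of a fixed positive characteristic, or monotone subadditive functions of the set of cut arcs, then $O(n^2/\eps^2)$ hyperedges suffice. For the first family, this is the bound that Kenneth and Krauthgamer conjectured for all submodular hypergraphs.
\end{enumerate}
The last two results follow from the first by lifting cuts to group elements. The first is proved by observing a random walk on the group through noise of maximum entropy.
\end{abstract}

\section{Introduction}

Many objects of interest are sums of a large number of simple terms, and sparsification asks how few of these terms are enough to stand in for the whole. Formally, let $f_1,\dots,f_m:\Omega\ra\R^{\geq0}$ and $F=\sum_i f_i$. A $(1\pm\eps)$ \emph{sparsifier} of $F$ is a vector of weights $w\geq0$ such that for every $x\in\Omega$,
\[
(1-\eps)F(x)\leq\sum_{i=1}^m w_if_i(x)\leq(1+\eps)F(x).
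\]
Its \emph{size} is the number of non-zero weights. For the cuts of a graph on $n$ vertices, Bencz\'ur and Karger \cite{BK96} achieved size $O(n\log(n)/\eps^2)$, and Batson, Spielman, and Srivastava \cite{BSS09} removed the logarithm. Kogan and Krauthgamer \cite{KK15} took up the question for hypergraphs, where Chen, Khanna, and Nagda \cite{CKN20} later achieved size $O(n\log(n)/\eps^2)$.

A broader model lets each hyperedge $e$ of $H=(V,E)$ carry its own \emph{splitting function} $g_e:2^e\ra\R^{\geq0}$, so that
\[
\cut_H(S)=\sum_{e\in E}g_e(S\cap e).
\]
The basic problem in this model is to identify the properties of the functions $g_e$ that make sparsification possible. Most of the attention has gone to submodularity \cite{RY22,KZ23,KK24}. Jambulapati, Lee, Liu, and Sidford \cite{JLLS23} sparsified sums of seminorms on $\R^n$ to $\widetilde O(n/\eps^2)$ terms, which covers symmetric submodular functions by way of the Lov\'asz extension. Khanna, Putterman, and Sudan \cite{KPS24a} then \emph{lifted} other classes into this one. They simulated monotone submodular hypergraphs with $n+1$ vertices and directed hypergraphs with $n^2+1$ vertices, and they asked whether the method extends to all submodular functions. For that class, Kenneth and Krauthgamer \cite{KK24} proved a bound of $O(n^3/\eps^2)$ and conjectured a quadratic one. Bao, Cai, Chen, He, and Zhang \cite{BCCHZ26} recently obtained $O(n^2\log(n)/\eps^2)$.

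A second line of work removes the logarithmic factors. Reis and Rothvoss \cite{RR26} gave linear-size sparsifiers for $\ell_1$. Building on their method, Basu, Kothari, Meka, and Tudose \cite{BKMT26} did the same for abelian Cayley graphs and binary linear codes, improving on \cite{KPS24b}. There are also linear-size results for cones with self-concordant barriers \cite{Liu26,Fri26}. These proofs use convex geometry, characters, or a barrier adapted to the summands. Sums of certain non-convex losses of linear forms were sparsified in \cite{JLLS24}, under growth conditions and with a polylogarithmic overhead.

Here we replace norms, as the target of a lifting, by a class that is defined by the triangle inequality and nothing else. We now describe the results.

\subsection{Optimal Sparsifiers for Sums of Length Functions}

A \emph{length function} on a group $\Gamma$ is a function $f:\Gamma\ra\R^{\geq0}$ with
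\[
f(1)=0,\qquad f(x^{-1})=f(x),\qquad f(xy)\leq f(x)+f(y).
\]
Equivalently, $f(x^{-1}y)$ is a left-invariant pseudometric. Our main result is the following:

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a finite group, not necessarily abelian, and let $0<\eps<1$. Every sum of length functions on $\Gamma$ has a $(1\pm\eps)$ sparsifier of size $O(\log|\Gamma|/\eps^2)$.
\end{theorem}

The implied constant is absolute. In particular, the bound does not depend on the number of terms or on the range of their values. For example, let a code $\mathcal C$ be a subgroup of $\Gamma_1\times\dots\times\Gamma_m$, and give each finite group $\Gamma_i$ any invariant metric. Then $O(\log|\mathcal C|/\eps^2)$ reweighted coordinates preserve all distances in $\mathcal C$. For binary linear codes in the Hamming metric, this is the bound of \cite{BKMT26}. Theorem~\ref{thm:main} gives it equally for the Lee metric, the sum-rank metric, and the Kendall and Ulam metrics on permutations.

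\subsection{Tight Bounds for Monotone Subadditive Hypergraphs}

A set function $g$ is \emph{subadditive} if $g(S\cup T)\leq g(S)+g(T)$. Monotone subadditive functions are the complement-free valuations of economics. They contain the coverage, monotone submodular, and XOS functions, as well as costs such as that of a cheapest set cover of $S$. They need not extend to seminorms on $\R^n$, and set cover costs can be a factor $\Omega(\log n)$ away from any function that does (see \cite{BR11}). Thus the results on sums of norms do not apply to them.

The only earlier bound we know for this class comes from sensitivity sampling \cite{RY22,KZ23}. Since $f_i(S)/F(S)\leq\sum_v f_i(\{v\})/F(\{v\})$, the sensitivities sum to $O(n)$, and a union bound over all cuts gives size $O(n^2/\eps^2)$. We determine the right answer:

\begin{theorem}\label{thm:subadditive}
Every hypergraph on $n$ vertices with monotone subadditive splitting functions has a $(1\pm\eps)$ cut sparsifier with $O(n/\eps^2)$ hyperedges. More generally, this holds whenever every splitting function satisfies $g(S\sd T)\leq g(S)+g(T)$, where $\sd$ is symmetric difference.
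\end{theorem}

The more general condition also holds for symmetric submodular functions (hence for ordinary hyperedges) and for parities. These types may be mixed in a single hypergraph. The bound is optimal even for exponentially small $\eps$:

\begin{theorem}\label{thm:lower}
For all large $n$ and all $2^{-n/4}\leq\eps\leq1/30$, there is a hypergraph on $n$ vertices with monotone subadditive splitting functions for which every $(1\pm\eps)$ cut sparsifier has $\Omega(n/\eps^2)$ hyperedges.
\end{theorem}

\subsection{Cut Sparsifiers for Directed Splitting Functions}

We next consider splitting functions that are neither monotone nor symmetric. Let $\delta(S)=S\times(V-S)$ be the set of arcs leaving $S$. A \emph{cooperative cut function} has the form $g(S)=\phi(\delta(S))$, where $\phi$ is monotone and subadditive on sets of arcs and $\phi(\emptyset)=0$. The case of submodular $\phi$ was introduced in \cite{JB11}. A \emph{cut-rank function} has the form
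\[
g(S)=\rank M[S,V-S].
\]
Here $M$ is a matrix of any size whose rows and columns are labeled by vertices, and $M[S,V-S]$ keeps the rows with labels in $S$ and the columns with labels outside $S$. Cut-rank functions are submodular, and they are the cut capacities of linear relay networks \cite{ADT11}. Both families contain the directed hyperedges.

\begin{theorem}\label{thm:directed}
Fix a prime $p$. Suppose each splitting function of a hypergraph on $n$ vertices is a cooperative cut function or a cut-rank function over a field of characteristic $p$. Then the hypergraph has a $(1\pm\eps)$ cut sparsifier with $O(n^2\log(p)/\eps^2)$ hyperedges.
\end{theorem}

For cut-rank functions in fixed characteristic, this gives a quadratic lifting in the spirit of the question of \cite{KPS24a}, and it removes the logarithm from the bound of \cite{BCCHZ26}. We do not settle the conjecture of \cite{KK24} in full, because we do not know a lifting of this size for arbitrary submodular functions. Also, our results concern the size of sparsifiers. The construction solves linear programs with a constraint for every cut, and we do not claim a running time polynomial in $n$.

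\subsection{Overview}

The proof studies the cone generated by the vectors $(f_1(x),\dots,f_m(x))$. If the part of this cone inside the unit cube correlates poorly with a random Gaussian vector, then sparsifiers exist. A point of the cone is given by a measure on $\Gamma$, which we use as the jump rates of a random walk. We then observe the position of the walk after multiplying it by noise, chosen to have maximum entropy among all products of such walks of a given total duration. By the triangle inequality, this noise changes each $f_i$ only a little. By maximality, the information that survives the noise is at most an increment of the maximum entropy. These increments telescope over all scales to at most $\log|\Gamma|$.

Several ingredients have precedents. Sparsification by repeated partial coloring follows \cite{RR20,RR26}, and our use of volume to pass from an asymmetric body to a symmetric one is inspired by \cite{RR26}. Finding a partial coloring by optimizing a random linear function is due to Eldan and Singh \cite{ES18}. Entropy increments of random walks go back to \cite{KV83}. The entropy of unions of random sets was used for sparsification in \cite{BG25}, and smoothing by a Gibbs measure in \cite{JLLS23}.

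Section~\ref{sec:prelim} collects definitions and standard inequalities. Section~\ref{sec:reduction} reduces sparsification to a bound on Gaussian width, and Section~\ref{sec:width} proves this bound for length functions. Section~\ref{sec:lifts} gives the liftings, and Section~\ref{sec:lower} gives the lower bounds.

\section{Preliminaries}\label{sec:prelim}

Logarithms are natural, and $a\lesssim b$ means that $a\leq Cb$ for an absolute constant $C$. We write $2^\Z$ for the set of all integer powers of two. Hypergraphs may have parallel hyperedges with different splitting functions. We regard each $g_e$ as the function $S\mapsto g_e(S\cap e)$ on $2^V$.

\begin{definition}
For a non-negative measure $\nu$ on a finite set $\Omega$ and $f:\Omega\ra\R$, write $\nu(f)=\sum_x\nu(x)f(x)$. The \textbf{value cone} of $f_1,\dots,f_m:\Omega\ra\R^{\geq0}$ is
\[
K(f_1,\dots,f_m)=\{(\nu(f_1),\dots,\nu(f_m)):\nu\geq0\}.
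\]
\end{definition}

\begin{definition}
The \textbf{Gaussian width} of a compact set $A\subseteq\R^m$ is $\gw(A)=\E\max_{a\in A}\langle\gamma,a\rangle$, where $\gamma$ is a standard Gaussian vector in $\R^m$.
\end{definition}

We need two classical facts about volume, both of which can be found in \cite{AGM15}.

\begin{theorem}[Urysohn; Rogers and Shephard]\label{thm:volume}
For every compact convex set $A\subseteq\R^m$,
\[
\vol(A)^{1/m}\leq\frac{6\gw(A)}m\qquad\text{and}\qquad\vol(A-A)\leq4^m\vol(A).
\]
\end{theorem}

The usual form of the first inequality is $(\vol(A)/\vol(B_2^m))^{1/m}\leq\gw(A)/\E\|\gamma\|_2$. The form above follows because $\vol(B_2^m)^{1/m}\leq\sqrt{2\pi e/m}$ and $\E\|\gamma\|_2\geq\sqrt{2m/\pi}$.

We write $H(\cdot)$ for entropy and $I(\cdot\,;\cdot)$ for mutual information. We use the data processing inequality, and the fact that $I(X;Y_1,\dots,Y_r)\leq\sum_jI(X;Y_j)$ when the $Y_j$ are independent given $X$. The next inequality is also standard (see \cite{RZ16}).

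\begin{lemma}\label{lem:info}
Let $Y$ be a finitely valued random variable, jointly distributed with a standard Gaussian vector $\gamma\in\R^m$. If $D\in\R^m$ is a function of $Y$, then
\[
\E\langle\gamma,D\rangle\leq\sqrt{2\,I(\gamma;Y)\,\E\|D\|_2^2}.
\]
\end{lemma}

\begin{proof}
For $\theta>0$ and each value $y$, the variational formula for relative entropy gives
\[
\theta\,\E[\langle\gamma,D(y)\rangle\mid Y=y]\leq \mathrm{KL}\big(\mathrm{law}(\gamma\mid Y=y)\,\big\|\,\mathrm{law}(\gamma)\big)+\theta^2\|D(y)\|_2^2/2.
\]
Average over $y$ and optimize $\theta$.
\end{proof}

\section{From Gaussian Width to Sparsification}\label{sec:reduction}

This section makes no use of groups. Let $\calF$ be any class of non-negative functions on a finite set $\Omega$ that is closed under multiplication by positive scalars.

\begin{definition}
The class $\calF$ has \textbf{width parameter} $d>0$ if for every $m$ and all $f_1,\dots,f_m\in\calF$,
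\[
\gw\big(K(f_1,\dots,f_m)\cap[0,1]^m\big)\leq\sqrt{dm}.
\]
\end{definition}

We first show how to discard a constant fraction of the terms of a sum from such a class.

\begin{theorem}\label{thm:step}
Suppose $\calF$ has width parameter $d$. Let $f_1,\dots,f_m\in\calF$ and $F=\sum_if_i$, and suppose that $\beta=10^4\sqrt{d/m}$ is at most $1$. Then the polytope
\[
P=\Big\{z\in[-1,1]^m:\ \Big|\sum_iz_if_i(x)\Big|\leq\beta F(x)\ \text{ for all }x\in\Omega\Big\}
\]
contains a point with at least $m/30$ coordinates equal to $-1$.
\end{theorem}

\begin{proof}
Put $\eta=10^{-4}$, so that $\sqrt{dm}=\eta\beta m$. Let $K=K(f_1,\dots,f_m)$, and define
\[
T=\{a\in K:\|a\|_1\leq m/\beta\}+[0,\eta]^m.
\]
This is a convex body in the non-negative orthant, and its points have $\ell_1$ norm at most $2m/\beta$.

First, we bound the volume of $T$. The function $y\mapsto\vol(T\cap(y-T))$ has integral $\vol(T)^2$ and is supported on $2T$. So there is a $y\in2T$ with
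\[
\vol(T\cap(y-T))\geq2^{-m}\vol(T).
\]
Every point of $T\cap(y-T)$ lies between $0$ and $y$ in each coordinate. Set $\alpha_i=y_i+1/\beta$. Then $\sum_i\alpha_i\leq5m/\beta$, and so $\prod_i\alpha_i\leq(5/\beta)^m$. Dividing the $i$th coordinate by $\alpha_i$ for every $i$ maps $T\cap(y-T)$ into
\[
B=\big(K(f_1/\alpha_1,\dots,f_m/\alpha_m)\cap[0,1]^m\big)+[0,\eta\beta]^m.
\]
By hypothesis, $\gw(B)\leq\sqrt{dm}+\eta\beta m=2\eta\beta m$. Theorem~\ref{thm:volume} now gives $\vol(B)^{1/m}\leq12\eta\beta$, and then
\begin{equation}\label{eq:vol}
\vol(T-T)^{1/m}\leq4\vol(T)^{1/m}\leq4\cdot2\cdot\frac5\beta\cdot12\eta\beta=480\eta.
\end{equation}

Next, call $\xi\in[-1,1]^m$ \emph{bad} if some maximizer of $\langle\xi,z\rangle$ over $P$ has at most $m/15$ coordinates in $\{-1,1\}$. The maximum is at most $m$. Note also that the point of $K$ given by a measure $\nu$ has $\ell_1$ norm $\nu(F)$. Hence linear programming duality gives $a,a'\in K$ and $v\in\R^m$ with
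\[
\xi=v+a-a',\qquad\|v\|_1+\beta\|a\|_1+\beta\|a'\|_1\leq m.
\]
If $\xi$ is bad, then by complementary slackness $v$ has at most $m/15$ non-zero coordinates. Round $v/\eta$ toward zero to get $u\in\Z^m$. Then
\[
\xi\in\eta u+(T-T),\qquad\|u\|_1\leq m/\eta,\qquad|\{i:u_i\neq0\}|\leq m/15.
\]
To count the possible $u$, let $\pi(0)=1$ and $\pi(j)=(\eta/2)e^{-\eta|j|}$ for integers $j\neq0$. Then $\sum_j\pi(j)\leq2$, while every possible $u$ has $\prod_i\pi(u_i)\geq(\eta/2)^{m/15}e^{-m}\geq(2e)^{-m}$. So there are at most $(4e)^m\leq11^m$ of them.

By \eqref{eq:vol}, the bad vectors lie in a set of volume at most $(11\cdot480\eta)^m\leq1$. The cube $[-1,1]^m$ has volume $2^m$, so some $\xi$ is not bad. A maximizer $z$ for this $\xi$ has more than $m/15$ coordinates in $\{-1,1\}$. Since $P=-P$, one of $z$ and $-z$ is the desired point.
\end{proof}

\begin{corollary}\label{cor:sparsify}
If $\calF$ has width parameter $d$ and $0<\eps<1$, then every sum of functions from $\calF$ has a $(1\pm\eps)$ sparsifier of size $O(d/\eps^2)$.
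\end{corollary}

\begin{proof}
Let $M=(1.2\cdot10^6)^2d/\eps^2$, and start with all weights equal to $1$. Suppose that in round $j$ there are $m_j>M$ non-zero weights. Apply Theorem~\ref{thm:step} to the corresponding functions $w_if_i$, and replace $w_i$ by $w_i(1+z_i)$. The weights stay non-negative, and $m_{j+1}\leq\frac{29}{30}m_j$. At each $x$, the weighted sum changes by a factor in $[1-\beta_j,1+\beta_j]$, where $\beta_j=10^4\sqrt{d/m_j}$. Summing backwards from the last round,
\[
\sum_j\beta_j\leq\frac{10^4\sqrt{d/M}}{1-\sqrt{29/30}}\leq6\cdot10^5\sqrt{d/M}=\eps/2.
\]
So the overall factor lies between $1-\eps/2$ and $e^{\eps/2}\leq1+\eps$, and at most $M$ weights remain.
\end{proof}

\begin{remark}
A uniformly random $\xi$ is bad with probability at most $2^{-m}$. The sparsifier can therefore be found by solving $O(\log m)$ linear programs in expectation, each with $O(m+|\Omega|)$ constraints.
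\end{remark}

\section{Width Bounds for Length Functions}\label{sec:width}

Our goal in this section is the following theorem. Together with Corollary~\ref{cor:sparsify}, it proves Theorem~\ref{thm:main}. (On the trivial group every length function is zero, so there is nothing to prove.)

\begin{theorem}\label{thm:width}
If $f_1,\dots,f_m$ are length functions on a finite group $\Gamma$, then
\[
\gw\big(K(f_1,\dots,f_m)\cap[0,1]^m\big)\lesssim\sqrt{m\log|\Gamma|}.
\]
\end{theorem}

The set in the theorem is a polytope. Fix a representing measure for each of its vertices. For a Gaussian vector $\gamma$, let $\nu_\gamma$ be the measure of the vertex that maximizes $\langle\gamma,\cdot\rangle$. Then $\nu_\gamma$ takes finitely many values, $\nu_\gamma(f_i)\leq1$ for all $\gamma$ and $i$, and the quantity we must bound is
\[
\E\sum_i\gamma_i\,\nu_\gamma(f_i).
\]
Let $\bar\nu=\E\nu_\gamma$. To record how much of $f_i$ lives at the scale $\lambda>0$, define
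\[
\omega_i(\lambda)=\frac{\bar\nu\big(\min(f_i,\lambda)^2\big)}\lambda,\qquad W(\lambda)=\sum_i\omega_i(\lambda).
\]
For $y\geq0$ we have $\min(y,\lambda)^2/\lambda\leq y$, and summing two geometric series gives $\sum_{\lambda\in2^\Z}\min(y,\lambda)^2/\lambda\leq4y$. Hence
\begin{equation}\label{eq:omega}
\omega_i(\lambda)\leq1,\qquad\sum_{\lambda\in2^\Z}W(\lambda)\leq4m.
\end{equation}
We will often use that a length function satisfies $|f(xyz)-f(y)|\leq f(x)+f(z)$.

\subsection{Walks and Noise}

\begin{definition}
A \textbf{walk} of duration $t$, driven by $\gamma$, is generated as follows. Given $\gamma$, each $x\in\Gamma$ arrives as a \emph{jump} according to an independent Poisson process of rate $\nu_\gamma(x)$ on $[0,t]$. The \textbf{endpoint} of the walk is the product of the jumps in order of arrival. Its \textbf{$i$-cost} is the sum of $f_i$ over the jumps. Let $P_t$ be the law of the endpoint when $\gamma$ is also random.
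\end{definition}

Note that the value of $f_i$ at the endpoint is at most the $i$-cost. Given any $\gamma$, the $i$-cost has mean at most $t$.

\begin{definition}
For $s>0$, let $\calN_s$ be the closure of the set of convolutions $P_{t_1}*\dots*P_{t_r}$ with $r\geq1$ and $t_1+\dots+t_r\leq s$. These are the laws of products of independent walks, each driven by its own Gaussian vector. Define
\[
\calH(s)=\max_{Q\in\calN_s}H(Q),\qquad h(s)=\calH(s)-\calH(s/2).
\]
\end{definition}

The function $\calH$ is non-decreasing and takes values in $[0,\log|\Gamma|]$. So $h\geq0$, and
\begin{equation}\label{eq:h}
\sum_{s\in2^\Z}h(s)\leq\log|\Gamma|.
\end{equation}
This is the only place where the size of the group enters. We next check that noise from $\calN_s$ is short in every one of the length functions.

\begin{lemma}\label{lem:tail}
Let $L$ be the $i$-cost of a walk of duration at most $s$, or let $L=f_i(Z)$, where the law of $Z$ is in $\calN_s$. Then $\E L\leq s$, and for every $\lambda\geq2s$,
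\[
\Pr[L\geq\lambda]\leq\frac{4s}\lambda\,\omega_i(\lambda).
\]
\end{lemma}

\begin{proof}
Both conclusions are closed conditions on the law of $Z$. By the triangle inequality, it is therefore enough to treat the total $i$-cost $L$ of independent walks with total duration at most $s$. Condition on the driving vectors. The jumps then form a Poisson process on $\Gamma$ whose intensity $\mu$ satisfies $\mu(f_i)\leq s$. This gives $\E L\leq s$.

Let $L'$ be the sum of $\min(f_i,\lambda)$ over the jumps. If $L\geq\lambda$, then $L'\geq\lambda$. Under our conditioning, $L'$ has mean at most $s\leq\lambda/2$ and variance $\mu(\min(f_i,\lambda)^2)$. By Chebyshev's inequality, the conditional probability that $L'\geq\lambda$ is at most $4\mu(\min(f_i,\lambda)^2)/\lambda^2$. Now average over the driving vectors, using $\E\mu\leq s\bar\nu$.
\end{proof}

The key step is to find noise in $\calN_s$ that hides nearly everything about a much shorter walk.

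\begin{lemma}\label{lem:noise}
Let $s,t\in2^\Z$ with $t\leq s/2$. There is a law $Q_{s,t}\in\calN_s$ such that, for independent $X\sim P_t$ and $Z\sim Q_{s,t}$,
\[
I(X;XZ)\leq\frac{2t}s\,h(s).
\]
\end{lemma}

\begin{proof}
Split $[s/2,s]$ into $s/(2t)$ intervals of length $t$. On one of them, say $[r,r+t]$, the function $\calH$ increases by at most $(2t/s)h(s)$. Let $Q_{s,t}$ have maximum entropy in $\calN_r\subseteq\calN_s$. The law of $XZ$ is $P_t*Q_{s,t}$, which lies in $\calN_{r+t}$. Multiplication by a fixed group element is a bijection, so $H(XZ\mid X)=H(Z)$. Thus
\[
I(X;XZ)=H(XZ)-H(Z)\leq\calH(r+t)-\calH(r).\qedhere
\]
\end{proof}

\subsection{Estimating One Scale}

We cut the values of the functions into layers. For $\lambda\in2^\Z$ and $y\geq0$, let
\[
\psi_\lambda(y)=\min(y,8\lambda)-\min(y,4\lambda).
\]
This function is $1$-Lipschitz, vanishes on $[0,4\lambda]$, and takes values in $[0,4\lambda]$. Moreover, $\sum_{\lambda\in2^\Z}\psi_\lambda(y)=y$. The contribution of the layer $\lambda$ to the width is
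\[
A(\lambda)=\E\sum_i\gamma_i\,\nu_\gamma(\psi_\lambda\circ f_i).
\]
For the rest of this subsection, fix $\lambda$ and write $\psi=\psi_\lambda$ and $\omega_i=\omega_i(\lambda)$. We approximate $A(\lambda)$ by using shorter and shorter walks and weaker and weaker noise. For $k\geq1$, put
\[
s_k=2^{-k}\lambda,\qquad t_k=4^{-k}\lambda.
\]

\begin{definition}
Let $X$ be the endpoint of a walk of duration $t_k$ driven by $\gamma$. A \textbf{level-$k$ reading} of $X$ is the tuple $Y=(XZ_1,\dots,XZ_7)$, where $Z_1,\dots,Z_7\sim Q_{s_k,t_k}$ are independent of each other and of everything else. Let $\hat f_i(Y)$ be the median of $f_i(XZ_1),\dots,f_i(XZ_7)$, and define
\[
A_k=\frac1{t_k}\,\E\sum_i\gamma_i\,\psi(\hat f_i(Y)).
\]
\end{definition}

Let $R_i$ be the median of $f_i(Z_1),\dots,f_i(Z_7)$, which is independent of $\gamma$ and of the walk. At least four of the seven values $f_i(XZ_j)$ are within $R_i$ of $f_i(X)$, so
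\begin{equation}\label{eq:median}
|\hat f_i(Y)-f_i(X)|\leq R_i.
\end{equation}
Also, $\Pr[R_i\geq u]\leq\binom74\Pr[f_i(Z_1)\geq u]^4$ for every $u>0$. By Lemma~\ref{lem:tail}, the probability on the right is at most $s_k/u$, and for $u=\lambda$ it is at most $4\cdot2^{-k}\omega_i$. Since $\omega_i\leq1$, we get
\begin{equation}\label{eq:R}
\E R_i^2\lesssim s_k^2,\qquad\Pr[R_i\geq\lambda]\lesssim16^{-k}\omega_i.
\end{equation}

\begin{lemma}\label{lem:limit}
$A_k\ra A(\lambda)$ as $k\ra\infty$.
\end{lemma}

\begin{proof}
Fix $\gamma$ and $i$, and split $\E[\psi(\hat f_i(Y))\mid\gamma]$ according to the number of jumps. If there is no jump, then $\hat f_i(Y)=R_i$. This case contributes at most $4\lambda\Pr[R_i\geq\lambda]=o(t_k)$. With probability $t_k\nu_\gamma(x)+O(t_k^2)$, there is exactly one jump and it equals $x$. In this case, the mean of $\psi(\hat f_i(Y))$ is within $\E R_i=o(1)$ of $\psi(f_i(x))$. Two or more jumps occur with probability $O(t_k^2)$. Altogether,
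\[
\frac1{t_k}\E[\psi(\hat f_i(Y))\mid\gamma]\ra\nu_\gamma(\psi\circ f_i).
\]
The convergence is uniform in $\gamma$, because $\nu_\gamma$ takes finitely many values.
\end{proof}

To compare two consecutive levels, take one walk of duration $t_k$ driven by $\gamma$, and cut it into four quarters. Each quarter is a walk of duration $t_{k+1}$ driven by $\gamma$. Their endpoints $X_1,\dots,X_4$ multiply to the endpoint $X$ of the whole walk. Using independent noise, take a level-$k$ reading $Y$ of $X$ and a level-$(k+1)$ reading $Y_j$ of each $X_j$. Define $D\in\R^m$ by
\[
D_i=\sum_{j=1}^4\psi(\hat f_i(Y_j))-\psi(\hat f_i(Y)).
\]
Since $t_k=4t_{k+1}$, we have
\begin{equation}\label{eq:diff}
A_{k+1}-A_k=\frac1{t_k}\,\E\langle\gamma,D\rangle.
\end{equation}

\begin{lemma}\label{lem:variance}
For every $i$, $\E D_i^2\lesssim t_k^2\,\omega_i$.
\end{lemma}

\begin{proof}
Let $L_j$ be the $i$-cost of the $j$th quarter, and let $L=L_1+\dots+L_4$.

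First, we remove the noise. By \eqref{eq:median}, the difference $\psi(\hat f_i(Y))-\psi(f_i(X))$ has absolute value at most $\min(R_i,4\lambda)$. It is zero unless $L\geq\lambda$ or $R_i\geq\lambda$. Since $L$ and $R_i$ are independent, Lemma~\ref{lem:tail} and \eqref{eq:R} bound its second moment by
\[
\Pr[L\geq\lambda]\,\E R_i^2+16\lambda^2\Pr[R_i\geq\lambda]\lesssim4^{-k}\omega_is_k^2+16^{-k}\lambda^2\omega_i=2t_k^2\omega_i.
\]
The same calculation at level $k+1$ applies to each quarter. It remains to bound the second moment of
\[
D_i'=\sum_{j=1}^4\psi(f_i(X_j))-\psi(f_i(X)).
\]

If $L\leq4\lambda$, then all five terms vanish. Otherwise, some $j$ has $L_j\geq\lambda$. For this $j$, the triangle inequality gives $|f_i(X)-f_i(X_j)|\leq L-L_j$, and the terms of the other three quarters add up to at most $L-L_j$. So $|D_i'|\leq2(L-L_j)$. We also always have $|D_i'|\leq16\lambda$. Multiplying the two bounds,
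\[
(D_i')^2\leq32\lambda\sum_{j=1}^4\mathbf 1[L_j\geq\lambda]\,(L-L_j).
\]
Given $\gamma$, the variable $L-L_j$ is independent of $L_j$ and has mean at most $t_k$. By Lemma~\ref{lem:tail},
\[
\E(D_i')^2\leq32\lambda t_k\sum_{j=1}^4\Pr[L_j\geq\lambda]\lesssim t_k^2\omega_i.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:scale}
For every $\lambda\in2^\Z$,
\[
A(\lambda)\lesssim\sum_{k\geq1}2^{-k/2}\sqrt{h(2^{-k}\lambda)\,W(\lambda)}.
\]
\end{corollary}

\begin{proof}
The five readings $Y,Y_1,\dots,Y_4$ consist of $35$ group elements. Given $(X_1,\dots,X_4)$, these are independent of each other and of $\gamma$. Each is an endpoint multiplied by the noise that Lemma~\ref{lem:noise} provides for it. As $t_k/s_k=2^{-k}$, we get
\[
I(\gamma;Y,Y_1,\dots,Y_4)\leq I(X_1,\dots,X_4;Y,Y_1,\dots,Y_4)\lesssim2^{-k}\big(h(s_k)+h(s_{k+1})\big).
\]
The vector $D$ is a function of the readings. So \eqref{eq:diff}, Lemma~\ref{lem:info}, and Lemma~\ref{lem:variance} give
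\[
A_{k+1}-A_k\lesssim\sqrt{2^{-k}\big(h(s_k)+h(s_{k+1})\big)W(\lambda)}.
\]

For a level-$1$ reading $Y$, we similarly have $I(\gamma;Y)\lesssim h(s_1)$. The value $\psi(\hat f_i(Y))$ is at most $4\lambda$, and it is zero unless the $i$-cost of the walk or $R_i$ is at least $\lambda$. By Lemma~\ref{lem:tail} and \eqref{eq:R}, its second moment is $O(\lambda^2\omega_i)$. Since $t_1=\lambda/4$, Lemma~\ref{lem:info} gives $A_1\lesssim\sqrt{h(s_1)W(\lambda)}$. Finally, Lemma~\ref{lem:limit} shows that $A(\lambda)=A_1+\sum_{k\geq1}(A_{k+1}-A_k)$, and the claim follows.
\end{proof}

\subsection{Summing over Scales}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
The layers are non-negative, and $\sum_\lambda\nu_\gamma(\psi_\lambda\circ f_i)=\nu_\gamma(f_i)\leq1$. By dominated convergence, the width equals $\sum_{\lambda\in2^\Z}A(\lambda)$. We apply Corollary~\ref{cor:scale}, then the Cauchy--Schwarz inequality for each fixed $k$, and then \eqref{eq:omega} and \eqref{eq:h}:
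\[
\sum_{\lambda\in2^\Z}A(\lambda)\lesssim\sum_{k\geq1}2^{-k/2}\Big(\sum_{\lambda\in2^\Z}h(2^{-k}\lambda)\Big)^{1/2}\Big(\sum_{\lambda\in2^\Z}W(\lambda)\Big)^{1/2}\lesssim\sqrt{m\log|\Gamma|}.\qedhere
\]
\end{proof}

\section{Subadditive and Directed Hypergraph Sparsifiers}\label{sec:lifts}

We now return to hypergraphs. As in \cite{KPS24a}, we simulate each hyperedge separately, using one map on cuts that is shared by all hyperedges.

\begin{definition}
A hypergraph $H=(V,E)$ \textbf{lifts} to a finite group $\Gamma$ if there are a map $\vartheta:2^V\ra\Gamma$ and length functions $(f_e)_{e\in E}$ on $\Gamma$ such that $g_e(S)=f_e(\vartheta(S))$ for all $e\in E$ and $S\subseteq V$.
\end{definition}

\begin{corollary}\label{cor:lift}
If $H$ lifts to $\Gamma$, then $H$ has a $(1\pm\eps)$ cut sparsifier with $O(\log|\Gamma|/\eps^2)$ hyperedges.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to $\sum_ef_e$, and restrict its guarantee to the elements $\vartheta(S)$.
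\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:subadditive}]
A monotone subadditive $g$ satisfies $g(S\sd T)\leq g(S\cup T)\leq g(S)+g(T)$, so it is enough to prove the more general statement. Let $\Gamma$ be the group of subsets of $V\cup\{*\}$ under symmetric difference, and let $\vartheta(S)=S\cup\{*\}$. Define $f_e(\emptyset)=0$, and $f_e(x)=g_e(x\cap V)$ for $x\neq\emptyset$. Then $f_e(\vartheta(S))=g_e(S)$.

Every element of $\Gamma$ is its own inverse. The inequality $f_e(x\sd y)\leq f_e(x)+f_e(y)$ is immediate if one of $x$, $y$, and $x\sd y$ is empty. Otherwise it is our hypothesis on $g_e$. So $H$ lifts to a group of order $2^{n+1}$, and Corollary~\ref{cor:lift} applies.
\end{proof}

\begin{remark}
If $g$ is non-negative, symmetric, and submodular, then
\[
g(S\sd T)\leq g(S-T)+g(T-S)\leq g(S)+g(T).
\]
The first step is submodularity for disjoint sets. The second is submodularity for $S$ and $V-T$, together with symmetry. So Theorem~\ref{thm:subadditive} covers these functions as well.
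\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:directed}]
Let $\Gamma$ be the additive group $\F_p^{V\times V}$, and let $\vartheta(S)$ be the indicator vector of $\delta(S)$. This is the map that \cite{KPS24a} use for directed hypergraphs, read modulo $p$.

For a cooperative cut function $\phi(\delta(S))$, let $f(y)=\phi(\{(u,v):y_{uv}\neq0\})$. Negation preserves supports, and the support of a sum lies in the union of the supports. So $f$ is a length function, and $f(\vartheta(S))=\phi(\delta(S))$.

For a cut-rank function with matrix $M$, form $M_y$ by multiplying each entry with row label $u$ and column label $v$ by $y_{uv}$. Since the field contains $\F_p$, this is well defined, and $M_{y+y'}=M_y+M_{y'}$. Rank is subadditive and invariant under negation, so $f(y)=\rank M_y$ is a length function. The matrix $M_{\vartheta(S)}$ is $M[S,V-S]$ padded with zeros, so $f(\vartheta(S))=\rank M[S,V-S]$.

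Thus $H$ lifts to a group of order $p^{n^2}$, and Corollary~\ref{cor:lift} applies.
\end{proof}

\section{Size Lower Bounds for Subadditive Hypergraphs}\label{sec:lower}

We finish by showing that Theorem~\ref{thm:subadditive} cannot be improved. The construction uses the fact that subadditivity is automatic when all values on non-empty sets are within a factor of two of each other.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $q=\lfloor n/10\rfloor$, $\ell=\lfloor(30\eps)^{-2}\rfloor$, and $m=q\ell$. Then $1\leq\ell\leq2^{n/2}$ and $m=\Theta(n/\eps^2)$. Split $[m]$ into $q$ blocks of size $\ell$. Fix $y\in\R^m$, and let $\sigma\in\{-1,1\}^m$ be uniform. For a block $b$, the sum $\langle y_b,\sigma_b\rangle$ is symmetric, with second moment $\|y_b\|_2^2$ and fourth moment at most $3\|y_b\|_2^4$. By the Paley--Zygmund inequality, it is at least $\|y_b\|_2/2\geq\|y_b\|_1/(2\sqrt\ell)$ with probability at least $3/32>1/11$. The blocks are independent, so with probability at least $11^{-q}$,
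\begin{equation}\label{eq:halfspace}
\langle y,\sigma\rangle\geq\frac{\|y\|_1}{2\sqrt\ell}\geq15\eps\|y\|_1.
\end{equation}

The net theorem (see \cite{HW87,Mat02}) states that, for a set system of VC dimension $r$ on a finite probability space and $0<\tau\leq1/2$, some set of $O((r/\tau)\log(1/\tau))$ points meets every member of measure at least $\tau$. Halfspaces in $\R^m$ have VC dimension $m+1$. So there is a set $\Sigma$ of $O(mq11^q)$ sign vectors such that every $y$ satisfies \eqref{eq:halfspace} for some $\sigma\in\Sigma$. For large $n$, we have $|\Sigma|\leq2^{0.9n}\leq\binom n{\lfloor n/2\rfloor}$. Choose a map $S\mapsto\sigma(S)$ from the subsets of $V$ of size $\lfloor n/2\rfloor$ onto $\Sigma$. Take $m$ hyperedges equal to $V$, with splitting functions
\[
g_i(S)=\begin{cases}0&\text{if }S=\emptyset,\\2&\text{if }0<|S|<\lfloor n/2\rfloor,\\3+\sigma_i(S)&\text{if }|S|=\lfloor n/2\rfloor,\\4&\text{if }|S|>\lfloor n/2\rfloor.\end{cases}
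\]
Each $g_i$ is monotone and subadditive.

Suppose $w$ is a $(1\pm\eps)$ sparsifier of size at most $m/2$, and let $y_i=w_i-1$. Then $\|y\|_1\geq m/2$. A singleton cut shows that $|\sum_iy_i|\leq\eps m$. The cuts of size $\lfloor n/2\rfloor$ show that $|3\sum_iy_i+\langle y,\sigma\rangle|\leq4\eps m$ for every $\sigma\in\Sigma$. Hence $\langle y,\sigma\rangle\leq7\eps m$ on $\Sigma$. But \eqref{eq:halfspace} gives a $\sigma\in\Sigma$ with $\langle y,\sigma\rangle\geq7.5\eps m$, a contradiction.
\end{proof}

\begin{corollary}
For all large even $n$ and all $2^{-n/8}\leq\eps\leq1/30$, there is a hypergraph on $n$ vertices with cooperative cut functions for which every $(1\pm\eps)$ cut sparsifier has $\Omega(n^2/\eps^2)$ hyperedges.
\end{corollary}

\begin{proof}
Split $V$ into halves $U$ and $U'$, and build the functions $g_i$ above on $U'$. For each $u\in U$ and each $i$, add a hyperedge with splitting function $S\mapsto g_i(\{v\in U':(u,v)\in\delta(S)\})$. On cuts with $S\cap U=\{u\}$, only the hyperedges of $u$ are non-zero, and their argument ranges over all subsets of $U'$. So a sparsifier keeps $\Omega(n/\eps^2)$ hyperedges for each $u$.
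\end{proof}

\begin{remark}
Neither monotonicity nor subadditivity suffices alone. As $T$ ranges over the sets of size $\lfloor n/2\rfloor$, the functions $S\mapsto\mathbf 1[T\subseteq S]$ are monotone, and the functions $S\mapsto\mathbf 1[\emptyset\neq S\subseteq T]$ are subadditive. In either family, only the function indexed by $T$ is non-zero at $T$, so every sparsifier keeps all $\binom n{\lfloor n/2\rfloor}$ terms.
\end{remark}

\end{document}
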